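# Boundary measurements determine a generic anisotropic elastic body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dynamical measurements on an arbitrary open part of the boundary determine a generic smooth elastic medium in the whole body. In three dimensions this means the density and all 21 elasticities. No symmetry, analyticity, smallness or convexity is assumed, and the measurement time is optimal. The main step is a unique continuation theorem: in a generic medium, unique continuation holds at the speed of the fastest wave, although this fails in homogeneous media. We also show, for every medium, that the surface impedance tensor determines all material constants and that the measurements determine the boundary Taylor series.

## 1. Introduction

Hansen [H] studies waves in general anisotropic bodies through the operator relating surface displacement to surface traction. Its principal symbol is the surface impedance tensor. We ask whether this operator determines the body.

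### Setting

Let $d\in\{2,3\}$. Let $\Omega\subset\mathbb R^d$ be a bounded connected open set with smooth boundary, and let $\Sigma\subset\partial\Omega$ be open and nonempty.

An *elastic tensor* is a symmetric bilinear form on the space $\mathrm{Sym}_d$ of real symmetric matrices. We also view it as an operator on $\mathrm{Sym}_d$. A *medium* is a pair $m=(C,\rho)$, where $C(x)$ is a positive definite elastic tensor and $\rho(x)>0$. For $1\le j\le\infty$, let $\mathcal M^j(\overline\Omega)$ be the space of $C^j$ media.

Write $a\odot b=\frac12(a\otimes b+b\otimes a)$. Products are extended complex bilinearly. With strain $\varepsilon(u)=\frac12(\nabla u+\nabla u^T)$ and stress $\sigma(u)=C\varepsilon(u)$, the elastic wave equation is
$$\rho\,\partial_t^2u=\operatorname{div}\sigma(u).\tag{1.1}$$
For $f\in C_0^\infty((0,T)\times\Sigma)^d$, let $u^f$ be the solution with zero initial data and boundary traction $f$. The measurements are
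$$\mathcal R_m^T:\ f\mapsto u^f|_{(0,T)\times\Sigma}.$$
For smooth media and $\Sigma=\partial\Omega$, this is the inverse of the Dirichlet-to-Neumann map.

The Christoffel matrix is defined by $\Gamma(x,\xi)a=(C(a\odot\xi))\xi$. It determines $C$. Indeed, if $\Gamma\equiv0$, then $C_{ijkl}$ is symmetric in $i,j$ and antisymmetric in $j,l$, so it vanishes. Put
$$H(x,\xi)=\max_{|a|=1}\big(C(a\odot\xi,a\odot\xi)/\rho\big)^{1/2}.$$
This is a norm in $\xi$, and $H^2$ is the largest eigenvalue of $\Gamma/\rho$. Let $\operatorname{dist}_m$ be the path distance in $\overline\Omega$ for the dual norm. It is the travel time of the fastest waves.

### Previous results

For scalar wave equations, the inverse problem is solved by Belishev's boundary control method [B, KKL]. The method relies on Tataru's theorem [T] that unique continuation holds at exactly the speed of propagation. Elastic waves have several speeds. Even for isotropic media, the controllability theorem of Belishev and Lasiecka [BL] covers only the region filled by the slow waves.

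Isotropic uniqueness has been obtained by other methods. See [R, SUV] for results under geometric assumptions, and the recent preprints [O, DDDZ].

For anisotropic media, the best results known to me are the following.

- De Hoop, Nakamura and Zhai [dHNZ] prove uniqueness for piecewise analytic media that are transversely isotropic or orthorhombic, with known symmetry axes or planes.
- Uniqueness for fully anisotropic piecewise constant media, under assumptions on the interfaces, is proved in [dHNZ, CNO].
- Lassas, Ma, Oksanen, Salo and Zhai [LMOSZ] solve the problem linearized at a homogeneous isotropic medium. They describe the nonlinear problem as widely open.
- Ilmavirta, Salo, Schlüter and Windisch [ISSW] determine the boundary values of generic media. They leave normal derivatives open.

The last paper presents its result as a first step towards a conjecture of Ilmavirta and Schlüter [IS]: the Dirichlet-to-Neumann map determines generic $C$ and $\rho$ in $\Omega$.

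### New results

**Theorem 1 (generic uniqueness).** For each $1\le j\le\infty$ there is a residual set $\mathcal G\subset\mathcal M^j(\overline\Omega)$, independent of $\Sigma$, with the following property. If $m_1,m_2\in\mathcal G$ satisfy
$$\mathcal R^{2T}_{m_1}=\mathcal R^{2T}_{m_2},\qquad T>\max_{x\in\overline\Omega}\operatorname{dist}_{m_i}(x,\Sigma)\quad(i=1,2),$$
then $m_1=m_2$ in $\Omega$.

This proves the conjecture, with "generic" meaning that each of the two pairs $(C_i,\rho_i)$ lies in one fixed residual set. The time threshold is optimal. By finite propagation speed, $\mathcal R^{2T}_m$ does not see points at distance greater than $T$ from $\Sigma$.

**Theorem 2 (unique continuation at the fastest speed).** Let $m\in\mathcal G$, and let $O$ be a nonempty open subset of $\Omega$ or of $\partial\Omega$. Suppose that $u\in C^\infty(\mathbb R;H^1(\Omega)^d)$ solves (1.1) with zero traction and vanishes on $(-T,T)\times O$. Then
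$$u(t,x)=0\quad\text{whenever}\quad |t|+\operatorname{dist}_m(x,O)<T.$$

Slow plane waves show that this conclusion fails for homogeneous media.

**Theorem 3 (boundary determination for all media).** Let $d=3$.

(a) The surface impedance tensor of a single homogeneous half-space, as a function of tangential wave vector and frequency, determines $C$ and $\rho$.

(b) If $m_1,m_2$ are any smooth media and $\mathcal R^T_{m_1}=\mathcal R^T_{m_2}$ for some $T>0$, then $m_1-m_2$ vanishes to infinite order on $\Sigma$. In particular, $m_1=m_2$ if both are real analytic on $\overline\Omega$.

We do not prove interior uniqueness for every pair of smooth media, and we do not claim that $\mathcal G$ is open.

### Method

A pulse that meets an interface beyond the critical angle acquires a precursor and loses its sharp front [F]. Section 2 turns this effect into a uniqueness theorem for an arbitrarily weak interface. Such interfaces can be inserted by small perturbations of the medium, so a Baire category argument gives Theorem 2 in Section 3. Section 4 applies the boundary control method and uses rigid motions to identify the Euclidean coordinates. Section 5 proves Theorem 3.

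We use Holmgren's theorem in the following form. A solution of a square system with analytic coefficients that vanishes on one side of a noncharacteristic $C^1$ hypersurface vanishes near that hypersurface.

## 2. A slow front cannot cross a weak interface

### The Stroh matrix

Use orthonormal coordinates $x=(x',y)$, and let $n$ be the unit vector in the $y$ direction. For a tangential vector $\zeta'$ define
$$A_0a=(C(a\odot n))n,\qquad A_1a=(C(a\odot\zeta'))n,\qquad A_2=\Gamma(x,\zeta').\tag{2.1}$$
The Stroh matrix is
$$N(x,\zeta')=\begin{pmatrix}-A_0^{-1}A_1&A_0^{-1}\\ \rho-A_2+A_1^TA_0^{-1}A_1&-A_1^TA_0^{-1}\end{pmatrix}.$$
Its eigenvalues $q$, with multiplicity, are the roots of $\det(\Gamma(x,\zeta'+qn)-\rho)$. Its eigenvectors are $(a,(qA_0+A_1)a)$, where $\Gamma(x,\zeta'+qn)a=\rho a$. See [H, Appendix].

The matrix $N$ is symmetric for the nondegenerate form $\langle(a,b),(\tilde a,\tilde b)\rangle=a\cdot\tilde b+b\cdot\tilde a$, because
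$$\langle N(a,b),(\tilde a,\tilde b)\rangle=(b-A_1a)\cdot A_0^{-1}(\tilde b-A_1\tilde a)+\tilde a\cdot(\rho-A_2)a.$$
Let $\dot N[B]$ be the derivative of $N$ when $C$ varies in the direction of an elastic tensor $B$. Differentiate the last formula and evaluate it on eigenvectors $e=(a,b)$ and $\tilde e=(\tilde a,\tilde b)$ with eigenvalues $q$ and $\tilde q$. This gives
$$\langle\dot N[B]e,\tilde e\rangle=-B\big(a\odot(\zeta'+qn),\ \tilde a\odot(\zeta'+\tilde qn)\big).\tag{2.2}$$

Set $h=1/\lambda$ and $V=(v,h\sigma(v)n)$. The equation $\lambda^2\rho v=\operatorname{div}\sigma(v)$ is equivalent to
$$h\partial_yV=\mathbf NV.\tag{2.3}$$
Here $\mathbf N$ is obtained from $N(x,\zeta')$ by substituting $h\partial_{x'}$ for $\zeta'$, with a suitable ordering of the factors. No normal derivative of the medium occurs in $\mathbf N$.

### The interface theorem

Let $k\ge4$. Near $x=0$, let $m^-=(C,\rho)$ be an analytic medium and let $B(x')$ be an analytic field of elastic tensors. Put $m^+=(C+y^kB,\rho)$, and let $m=m^\pm$ for $\pm y\ge0$.

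Let $\psi_0$ be real analytic, with $\psi_0(0)=0$ and $d\psi_0(0)=(\xi',p)$. Fix $\eta>0$ and put
$$\psi=\psi_0-\eta|y|,\qquad N=N(0,\xi').$$
Let $\Pi_0$ be the Riesz projector of $N$ for the disc $|q-p|<\eta$, and let $E_0$ be its range. Call the remaining eigenvalues *outer*.

**Proposition 4.** Assume that:

1. every outer eigenvalue is simple and satisfies $|q-p|>\eta$;
2. there is a nonreal outer eigenvalue $q$, with eigenvector $e$, such that $w=\big((N-q)|_{E_0}\big)^{-k-1}\Pi_0\dot N[B(0)]e$ and $\overline w$ span $E_0$.

Then every $C^2$ solution of (1.1) near $(t,x)=(0,0)$ that vanishes for $t<\psi(x)$ vanishes near $(0,0)$.

We will test the Cauchy data on $y=0$ against waves from either side. The outer eigenvalues provide tests in all directions except those of $E_0$. A nonreal eigenvalue can be used from both sides, and the difference of the two tests supplies the missing directions.

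The test waves are convergent progressing waves, as in the work of Ludwig, Mizohata and Hamada. We construct them with majorant norms of the kind used for the analytic Goursat problem.

**Proof. Step 1: spaces of power series.** Introduce a variable $r$ and write $z=(x',y,r)$. For small $\mu>0$, assign the radius $\mu_a=\mu$ to each variable $x'_a$, the radius $\mu^2$ to $y$, and the radius $\mu^3$ to $r$. For $f=\sum f_\alpha z^\alpha/\alpha!$, set
$$w_\alpha=\frac{\mu^{|\alpha'|+2\alpha_y+3\alpha_r}}{|\alpha|!},\qquad \|f\|=\sum|f_\alpha|w_\alpha,\qquad \|f\|_*=\sum|f_\alpha|w_\alpha\Big(\frac{|\alpha|+1}{\alpha_y+1}\Big)^k.$$
Let $X$ and $X_*$ be the corresponding Banach spaces of scalar or vector valued series. Let $X'\subset X$ consist of the series independent of $y$. Elements of $X$ are holomorphic where $\sum|z_a|/\mu_a<1$, with locally uniform bounds in terms of their norms.

Write $\partial_a^{-1}$ for integration from $z_a=0$. On these spaces, $h$ denotes $\partial_r^{-1}$. The following bounds are checked on monomials. Their constants may depend on $k$, but not on $\mu$.

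- **(B1)** On both $X$ and $X_*$, the operators $z_a$ and $\partial_a^{-1}$ have norm $O(\mu_a)$. For $a\ne b$, the operator $\partial_a^{-1}\partial_b$ has norm $O(\mu_a/\mu_b)$. In particular, multiplication by a fixed analytic function $c(x)$ equals $c(0)+O(\mu)$.
- **(B2)** From $X$ to $X_*$, the operators $y^k$ and $\partial_y^{-1}y^{k-1}$ have norm $O(\mu^{2k})$. The operator $hy^{k-1}$ has norm $O(\mu^{2k+1})$.
- **(B3)** The map $\gamma f=\partial_r^kf|_{y=0}$ from $X_*$ to $X'$ has norm at most $\mu^{-3k}$.

**Step 2: progressing waves.** Fix an outer eigenvalue $q$, its eigenvector $e$, and its Riesz projector $\Pi$. It continues to analytic eigenvalues $q^\pm(x,\zeta')$ of the Stroh matrices $N^\pm$ of $m^\pm$. By the Cauchy–Kovalevskaya theorem, we can solve
$$\partial_y\theta^\pm=q^\pm(x,\partial_{x'}\theta^\pm),\qquad \theta^\pm(x',0)=\theta_0(x'):=\psi(x',0)-|x'|^2.$$
Comparing Taylor coefficients in $y$ gives $\theta^+-\theta^-=O(y^{k+1})$.

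Let $\Pi^\pm(x)$ be the corresponding projector of $N^\pm(x,\partial_{x'}\theta^\pm)$. Put
$$F^\pm=\Pi^\pm(x)\Pi+(1-\Pi^\pm(x))(1-\Pi),$$
so that $F^\pm(0)=I$. We omit the signs for the moment. Substituting $V=e^{\lambda\theta}FY$ in (2.3) gives
$$h\partial_yY=KY+hDY,\qquad D=-F^{-1}\partial_yF+D_1+hD_2.\tag{2.4}$$
Here $D_i$ is a differential operator in $x'$ of order at most $i$. Its coefficients involve only $m,\theta,F$ and their tangential derivatives.

The matrix $K=F^{-1}N(x,\partial_{x'}\theta)F-\partial_y\theta$ vanishes on $\operatorname{ran}\Pi$ and is an automorphism of $\ker\Pi$. Let $K^\dagger$ be its inverse on $\ker\Pi$, extended by zero on $\operatorname{ran}\Pi$.

Now read $h$ as $\partial_r^{-1}$. For a scalar $\varphi\in X'$, equation (2.4) follows from
$$Y=\varphi e+\mathcal TY,\qquad \mathcal T=\partial_y^{-1}\Pi D+K^\dagger h(\partial_y-D).$$
Move the tangential derivatives past the coefficients. Each term of $\mathcal T$ is then a product of analytic multipliers and of one or more of the operators
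$$\partial_y^{-1},\quad h,\quad \partial_y^{-1}\partial_{x'_a},\quad h\partial_y,\quad h\partial_{x'_a}.$$
By (B1), $\mathcal T=O(\mu)$ on both $X$ and $X_*$. So a Neumann series gives solutions $Y^\pm\in X$. Define
$$S_q^\pm\varphi:=(F^\pm Y^\pm)|_{y=0}=\varphi e+O(\mu\|\varphi\|).\tag{2.5}$$

**Step 3: comparison of the two sides.** We claim that
$$S_q^+-S_q^-=h^kL_q,\qquad L_q\varphi=-k!\,\varphi\,K^\dagger(0)^{k+1}\dot N[B(0)]e+O(\mu\|\varphi\|)\quad\text{in }X'.\tag{2.6}$$

We have $F^+-F^-=y^kF^-G$ with $G$ analytic. First order perturbation theory for a simple eigenvalue gives
$$G(0)e=-K^\dagger(0)\dot N[B(0)]e.$$
By (2.4), $D^+-D^-=-ky^{k-1}G+y^kD'$, where $D'$ has the same form as $D$. Hence $\mathcal T^+-\mathcal T^-=R_1+R_2+R_3$, where
$$R_1=k(K^+)^\dagger hy^{k-1}G,\qquad R_2=-k\,\partial_y^{-1}\Pi y^{k-1}G,$$
$$R_3=\big(\partial_y^{-1}\Pi-(K^+)^\dagger h\big)D'y^k+\big((K^+)^\dagger-(K^-)^\dagger\big)h(\partial_y-D^-).$$
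The matrix $(K^+)^\dagger-(K^-)^\dagger$ is divisible by $y^k$. By (B1) and (B2), as maps from $X$ to $X_*$,
$$R_1,R_3=O(\mu^{2k+1}),\qquad R_2=O(\mu^{2k}).$$
The range of $R_1$ is divisible by $y^{k-1}$. The ranges of $R_2$ and $R_3$ are divisible by $y^k$.

Now expand
$$Y^+-Y^-=\sum_{l\ge0}(\mathcal T^+)^l(R_1+R_2+R_3)Y^-.$$
Only the summand $(K^+)^\dagger h\partial_y$ of $\mathcal T^+$ can lower the order of vanishing in $y$. It lowers it by at most one. It also annihilates the range of $R_2$, whose elements take values in $\operatorname{ran}\Pi$. A term can therefore have nonzero trace on $y=0$ only if
$$l\ge k-1\ \text{ for }R_1,\qquad l\ge k+1\ \text{ for }R_2,\qquad l\ge k\ \text{ for }R_3.$$
Every surviving product contains at least $k$ factors $h$, and $h$ commutes with all the operators involved. Thus
$$(Y^+-Y^-)|_{y=0}=h^k\gamma(Y^+-Y^-).$$

By (B3), all terms except the one with $R_1$ and $l=k-1$ contribute a total of $\mu^{-3k}O(\mu^{3k+1}\|\varphi\|)$ to $\gamma(Y^+-Y^-)$. The exceptional term contributes exactly $k!\,(K^\dagger)^kGY^-|_{y=0}$. Since $F^+=F^-=I+O(\mu)$ on $y=0$, this proves (2.6).

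**Step 4: testing the solution.** Work in a small ball in $x$. Extend $u$ by zero to the past, and multiply it by a smooth function of $t$ that equals $1$ for $t\le t_1$ and $0$ for $t\ge2t_1$. Here $t_1>0$ is small. Keep the name $u$, and put $\hat u=\int e^{-\lambda t}u\,dt$. For $\operatorname{Re}\lambda\ge0$,
$$|\hat u|+|\nabla\hat u|=O(e^{-\psi\operatorname{Re}\lambda}),\qquad \lambda^2\rho\hat u-\operatorname{div}\sigma(\hat u)=O(e^{-t_1\operatorname{Re}\lambda}).\tag{2.7}$$

The Cauchy data
$$\mathbf U(s,x')=(\sigma(u)n,\,-\partial_tu)\big(s+\theta_0(x'),x',0\big)$$
are supported in $s\ge|x'|^2$. For a $\mathbb C^{2d}$-valued $\Phi\in X'$ and small $s$, define
$$J[\Phi](s)=\int\!\!\int_0^s\mathbf U(s-r,x')\cdot\Phi(x',r)\,dr\,dx'.$$
Let $\mathcal N$ be the vector space of those $\Phi$ for which $J[\Phi]$ vanishes near $s=0$.

Call a sign $\pm$ *allowed* for an outer eigenvalue $q$ if $\pm(q-p)+\eta\notin[0,\infty)$. Every outer eigenvalue has an allowed sign. For a nonreal one, both signs are allowed. We claim that
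$$S_q^\pm\varphi\in\mathcal N\quad\text{for every allowed sign and every }\varphi\in X'.\tag{2.8}$$

On the side $\pm y\ge0$ we have
$$\theta^\pm-\psi=-|x'|^2+\big(\pm(q-p)+\eta\big)|y|+O(|x||y|).$$
Since the sign is allowed, there is a ray from $0$ in the open right half-plane on which
$$\operatorname{Re}\big(\lambda(\theta^\pm-\psi)\big)\le-c|\lambda|\,(|x'|^2+|y|)\tag{2.9}$$
for small $x$ on that side.

For small $r_0>0$, put
$$(v,b)=e^{\lambda\theta^\pm}F^\pm\int_0^{r_0}e^{-\lambda r}Y^\pm\,dr.$$
This integral turns $\partial_r^{-1}$ into $1/\lambda$, up to a boundary term at $r_0$. Thus $\lambda^2\rho v=\operatorname{div}\sigma(v)$ and $\sigma(v)n=\lambda b$ hold up to errors bounded by a power of $|\lambda|$ times $|e^{\lambda(\theta^\pm-r_0)}|$.

Apply Green's formula to $\hat u$ and $\chi v$ on $\pm y>0$, where $\chi(x)$ is a cutoff equal to $1$ near $0$. The terms containing derivatives of $\chi$, and those containing the errors just described, decay exponentially on the ray by (2.7) and (2.9). So does the term containing the error in (2.7), provided $\operatorname{supp}\chi$ is small enough, since $\theta^\pm(0)=0$. Therefore, on the ray,
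$$\int_{y=0}\chi\,\big(\sigma(\hat u)n\cdot v-\lambda\hat u\cdot b\big)\,dx'=O(e^{-c'|\lambda|}).$$

The left side is the Laplace transform of a bounded, compactly supported function on $[0,\infty)$ that equals $J[S_q^\pm\varphi]$ near $0$. After multiplication by $e^{c'\lambda}$, it is of exponential type and is bounded on the imaginary axis and on the ray. The Phragmén–Lindelöf principle, applied in the two sectors between them, shows that the product is bounded in the right half-plane. The Paley–Wiener theorem gives (2.8).

**Step 5: conclusion.** The function $J[h^k\Phi]$ is the $k$-th primitive of $J[\Phi]$. So (2.6) and (2.8) give $L_q\varphi\in\mathcal N$ for every nonreal outer $q$.

The outer eigenvectors in (2.5) span $\ker\Pi_0$. By assumption 2, the leading vectors in (2.6) for $q$ and $\overline q$ complete them to a spanning set of $\mathbb C^{2d}$. Choose a basis from this set. The corresponding $2d$ operators define a map $(X')^{2d}\to(X')^{2d}$ with range in $\mathcal N$. This map is an invertible constant matrix plus $O(\mu)$. Hence $\mathcal N=(X')^{2d}$ for small $\mu$.

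The space $\mathcal N$ is the union of the closed subspaces $\{\Phi:J[\Phi]=0\text{ on }[0,1/l]\}$, with $l$ large. By Baire's theorem, one of them is the whole space. Take $\Phi$ to be an arbitrary polynomial in $x'$ and differentiate in $s$. Since $\mathbf U(s,\cdot)$ has compact support, we get $\mathbf U=0$ for $s<1/l$.

Thus $u$ has zero Cauchy data on $y=0$ near the origin. Holmgren's theorem, applied on each side, finishes the proof. ∎

## 3. Generic unique continuation

### Choosing the interface

We first show that a suitable interface exists for every front slower than the fastest wave. This includes fronts whose normal is an acoustic axis, that is, a direction in which $\Gamma$ has a multiple eigenvalue.

**Lemma 5.** There is a closed null set $\mathcal E$ in the space of constant media with the following property. Let $m\notin\mathcal E$ and $H(\xi)>1$, and put $\mathsf K=\ker(\Gamma(\xi)-\rho)\subset\mathbb R^d$. Then there is a unit vector $n$ such that:

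1. the polynomial $s\mapsto\det(\Gamma(\xi+sn)-\rho)$ vanishes at $0$ to order exactly $\dim\mathsf K\le d-1$, and its nonzero roots are simple;
2. it has a nonreal root $s_1$, with null vector $a_1$, such that every real linear map $\mathsf K\to\mathbb C$ has the form
$$a\mapsto B\big(a\odot\xi,\ a_1\odot(\xi+s_1n)\big)$$
for some real elastic tensor $B$.

**Proof.** *The exceptional set.* For $\xi\ne0$, the linear map $C\mapsto\Gamma(\xi)$ is onto $\mathrm{Sym}_d$. Symmetric matrices with a multiple eigenvalue have codimension two. By the dimension formula for semialgebraic sets, all media outside a semialgebraic null set have finitely many acoustic axes if $d=3$, and none if $d=2$.

Next consider vectors $\zeta=\alpha+i\beta$, with $\alpha,\beta$ real and independent, such that
$$\Gamma(\zeta)\overline\zeta=\rho\overline\zeta.\tag{3.1}$$
For the symmetric matrix $\sigma=C(\alpha\otimes\alpha+\beta\otimes\beta)$, this says that $\sigma\alpha=\rho\alpha$ and $\sigma\beta=-\rho\beta$. Hence $\alpha\perp\beta$. Such pairs form a set of dimension $2d-1$, and each pair imposes $2d-1$ independent linear conditions on $m$. So, outside another semialgebraic null set, (3.1) has finitely many such solutions.

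Let $\mathcal E$ be the closure of the union of these two null sets. It is still null, because they are semialgebraic.

*Simple roots.* Put $P(\zeta)=\det(\Gamma(\zeta)-\rho)$. Since $H(\xi)>1$, we have $\dim\mathsf K\le d-1$. The order of vanishing of $P(\xi+sn)$ at $s=0$ is at least $\dim\mathsf K$. Equality holds for $n\parallel\xi$, and hence for generic $n$.

The polynomial $P$ has degree $2d$ and has $2d$ distinct zeros on a generic line through the origin. It is therefore square-free. By Bertini's theorem, a generic line through $\xi$ meets $\{P=0\}$ transversally, at smooth points, away from $\xi$. So assertion 1 holds for all $n$ outside a proper algebraic set.

*Nonreal roots.* The point $\xi$ lies outside the convex body $\{H\le1\}$. Choose a supporting line through $\xi$ whose point of contact is not on an acoustic axis. For $d=3$ this is possible because there are infinitely many supporting lines through $\xi$, with distinct contact points.

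Near the contact point, all real zeros of $P$ lie in the body. Tilt the line slightly so that it misses the body. The roots near the contact point persist and cannot be real. Thus nonreal roots occur for an open set of $n$.

*Surjectivity.* Choose $n$ in this open set so that assertion 1 holds. Require also that $n$ is not parallel to $\operatorname{Im}\zeta$ for any of the finitely many solutions of (3.1), and that $n\notin\mathsf K$. Note that $n$ is not parallel to $\xi$, since all roots on a line through the origin are real. Put $\zeta=\xi+s_1n$ and
$$E=\mathsf K\odot\xi,\qquad E'=\operatorname{span}\{\operatorname{Re}(a_1\odot\zeta),\ \operatorname{Im}(a_1\odot\zeta)\}.$$

If $\dim E'=1$, then the quadratic form $(a_1\cdot x)(\zeta\cdot x)$ is proportional to its conjugate. Unique factorization gives $a_1\parallel\overline\zeta$, so (3.1) holds. This was excluded, so $\dim E'=2$.

If $E=E'$, then $a_1\odot\zeta=a\odot\xi$ for some $a\in\mathsf K\otimes\mathbb C$. Unique factorization gives $\zeta\parallel a$, and so $n\in\mathsf K$. This was also excluded.

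Hence $\dim(E\cap E')\le1$. Consequently every real bilinear form on $E\times E'$ extends to a symmetric form on $\mathrm{Sym}_d$. This is assertion 2. ∎

### Unique continuation is a $G_\delta$ condition

Fix an open ball $\mathbb B\supset\overline\Omega$. Let $Q\subset\mathbb R\times\mathbb B$ be a bounded open set for which the inclusion $H^1(Q)\subset L^2(Q)$ is compact. Let $U,V\subset Q$ be open. We say that a medium has the property $\mathrm{UC}(Q,U,V)$ if every weak solution of (1.1) in $H^1(Q)$ that vanishes on $U$ also vanishes on $V$.

**Lemma 6.** Let $\mathcal U\subset\mathcal M^j(\overline{\mathbb B})$ be open. Suppose that, for every finite $l\le j$, each element of $\mathcal U$ is a $C^l$ limit of $C^l$ media with the property $\mathrm{UC}(Q,U,V)$. Then the elements of $\mathcal U$ without this property form a meagre set.

**Proof.** Let $\mathcal O_i$ be the set of continuous media for which every solution with $u|_U=0$ and $\|u\|_{H^1(Q)}\le1$ satisfies $\|u\|_{L^2(V)}<1/i$.

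The complement of $\mathcal O_i$ is closed under uniform convergence of the media. Indeed, the offending solutions have a subsequence converging weakly in $H^1$ and strongly in $L^2$, and the limit solves the limiting equation.

So $\mathcal O_i$ is open in the uniform norm. By hypothesis, followed by smoothing if $j=\infty$, the set $\mathcal O_i\cap\mathcal U$ is dense in $\mathcal U$. The property holds on $\bigcap_i\mathcal O_i$. ∎

### Barriers

A *barrier* is a tuple $(x_0,\xi,n,\eta,M,R)$, with $|n|=1$, with $\eta,M,R>0$, and with $\overline{B(x_0,2R)}\subset\mathbb B$. Associate with it
$$y=n\cdot(x-x_0),\qquad \psi_0=\xi\cdot(x-x_0)-M|x-x_0|^2,\qquad \psi=\psi_0-\eta|y|,$$
$$Q=\{|x-x_0|<2R,\ |t-\psi|<R^2/2\},$$
$$U=Q\cap\big(\{t-\psi<-R^2/4\}\cup\{|x-x_0|>R\}\big).$$
Let $\Delta=\overline{B(x_0,2R)}\cap\{y=0\}$. At points of $\Delta$ we use the notation of Proposition 4 for the matrix $N(x,\partial_{x'}\psi_0(x))$, with $p=\xi\cdot n$.

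Call a medium *admissible* for the barrier if the following hold.

- **(A1)** $\det(\Gamma(x,d\psi_0\pm\eta n)-\rho)\ne0$ on $\overline{B(x_0,2R)}$, for both signs.
- **(A2)** At every point of $\Delta$, assumption 1 of Proposition 4 holds and $\dim E_0\le2$.
- **(A3)** On $\Delta$ there is a continuous nonreal outer eigenvalue $q(x)$, with a continuous eigenvector $e(x)$, such that $B\mapsto\Pi_0\dot N[B]e$ maps the real elastic tensors onto $E_0(x)$.

These conditions are open in the barrier and in the uniform norm of the medium.

**Lemma 7.** For a fixed barrier, the admissible media without the property $\mathrm{UC}(Q,U,Q)$ form a meagre set.

**Proof.** Polynomial media are dense. By Lemma 6, it suffices to approximate an admissible polynomial medium $(C,\rho)$ in $C^{k-1}$ by media with the property, for each $k\ge4$.

The spaces $E_0(x)$ are invariant under conjugation and have dimension at most two. Since $\Delta$ is contractible, they have a continuous real frame. So there is a continuous $w(x)\in E_0(x)$ such that $w$ and $\overline w$ span $E_0(x)$.

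By (A3), there is a continuous field $B(x')$ on $\Delta$ with
$$\Pi_0\dot N[B]e=(N-q)^{k+1}w.$$
Replace $B$ by a close polynomial approximation. Assumption 2 of Proposition 4 still holds at every point of $\Delta$. Put
$$m_\delta=\big(C+\delta\max(y,0)^kB(x'),\ \rho\big).$$
As $\delta\downarrow0$, these media converge to $(C,\rho)$ in $C^{k-1}$. They satisfy (A1) for small $\delta>0$.

Let $u$ be a solution for $m_\delta$ that vanishes on $U$. Mollify it in time, shrinking the time intervals slightly. Elliptic regularity in $x$ makes the result $C^2$. If it is nonzero, then $t-\psi(x)$ attains a minimum on its support, at a point with $|x-x_0|\le R$.

If $y\ne0$ at this point, (A1) and Holmgren's theorem give a contradiction. If $y=0$, Proposition 4 gives a contradiction. Letting the mollification parameter tend to zero gives $u=0$. ∎

### The residual set

Fix a countable dense family of barriers. Consider the following conditions on $m\in\mathcal M^j(\overline{\mathbb B})$.

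- **(G1)** $\mathrm{UC}(Q,U,Q)$ holds for every barrier in the family for which $m$ is admissible.
- **(G2)** Let $\kappa$ be any positive integer such that $\kappa^2\Gamma(x,\xi)>\rho(x)$ for all $x\in\overline{\mathbb B}$ and $|\xi|=1$. Let $x_0$ and $0<r<R$ be rational, with $\overline{B(x_0,R)}\subset\mathbb B$. Then every $H^1$ solution on $(-\kappa R,\kappa R)\times B(x_0,R)$ that vanishes for $|x-x_0|<r$ also vanishes for $|t|+\kappa|x-x_0|<\kappa R$.
- **(G3)** The closed set $\{x:m(x)\in\mathcal E\}$ has measure zero.

Each condition holds on a residual set. For (G1), this is Lemma 7.

For analytic media, (G2) follows from Holmgren's theorem by sweeping with the surfaces
$$\sqrt{t^2+a^2}+\kappa|x-x_0|=\kappa R,\qquad 0<a<\kappa R.$$
They are noncharacteristic for $x\ne x_0$. Lemma 6 then applies to each of the countably many choices of $\kappa,x_0,r,R$.

For (G3), the measure of $m^{-1}(\mathcal E)$ is upper semicontinuous in $m$. By Fubini's theorem, it vanishes after adding almost any small constant to $m$.

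Let $\mathcal G$ consist of the restrictions to $\overline\Omega$ of the media satisfying (G1)–(G3). Restriction is a continuous open surjection between Polish spaces, and such maps take residual sets to residual sets. So $\mathcal G$ is residual.

### Proof of Theorem 2

Extend $m$ to a medium satisfying (G1)–(G3). For $x\in\Omega$, put
$$\tau(x)=\min\big(T,\ \inf\{|t|:(t,x)\in\operatorname{supp}u\}\big).$$
If $0<t_1<\tau(x)$, then $u$ vanishes on $(-t_1,t_1)$ times a neighbourhood of $x$. Applying (G2) to time translates of $u$ gives $\tau(\tilde x)\ge\tau(x)-\kappa|\tilde x-x|$ whenever $|\tilde x-x|$ is less than the Euclidean distance from $x$ to $\partial\Omega$. Thus $\tau$ is locally Lipschitz.

If $O\subset\Omega$, then $\tau=T$ on $O$. If $O\subset\partial\Omega$, then $u$ has zero Cauchy data on $(-T,T)\times O$, so its extension by zero across this set is a solution. Applying (G2) with small balls centred outside $\overline\Omega$ shows that $\tau(x)\to T$ as $x$ tends to a point of $O$.

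It therefore suffices to prove
$$H(x,d\tau(x))\le1\quad\text{almost everywhere}.\tag{3.2}$$
Indeed, mollification and the convexity of $H$ then show that $\tau$ is 1-Lipschitz for $\operatorname{dist}_m$. This gives $\tau\ge T-\operatorname{dist}_m(\cdot,O)$, which is the theorem.

Suppose that $0<\tau(x_*)<T$, that $m(x_*)\notin\mathcal E$, and that for some $\xi$ and $M>1$,
$$\tau(x)\ge\tau(x_*)+\xi\cdot(x-x_*)-(M-1)|x-x_*|^2\quad\text{near }x_*.\tag{3.3}$$
We claim that $H(x_*,\xi)\le1$. Suppose not. Put $t_*=\tau(x_*)$. After reversing time if necessary, we have $(t_*,x_*)\in\operatorname{supp}u$.

Choose $n$ by Lemma 5. Choose $\eta>0$ smaller than the modulus of every nonzero root in that lemma. At $x_*$, the space $E_0$ is then the eigenspace of $N$ for the eigenvalue $\xi\cdot n$, and the form $\langle\cdot,\cdot\rangle$ is nondegenerate on it. Lemma 5 and (2.2) show that (A1)–(A3) hold at $x_*$. By continuity, $m$ is admissible for the barrier $(x_*,\xi,n,\eta,M,R)$ when $R$ is small.

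By (3.3), $\tau\ge t_*+\psi+|x-x_*|^2$ near $x_*$. So for small $R$ we have $0<t_*+t<\tau(x)$ on $\overline U$. Hence $u(t_*+\cdot,\cdot)$ vanishes near $\overline U$.

This vanishing, the admissibility of $m$, and the condition $(0,x_*)\in Q$ all persist for a nearby barrier from the countable family. Then (G1) contradicts $(t_*,x_*)\in\operatorname{supp}u$. The claim follows.

Finally, let $x$ be a point of differentiability of $\tau$ with $0<\tau(x)<T$ and $m(x)\notin\mathcal E$. For fixed $\delta>0$ and small $r$, the function
$$\tilde x\mapsto\tau(\tilde x)-d\tau(x)\cdot(\tilde x-x)+\delta|\tilde x-x|^2/r$$
attains its minimum over $\overline{B(x,r)}$ at an interior point $x_*$. There (3.3) holds with $|\xi-d\tau(x)|\le2\delta$. Letting $r\to0$ and then $\delta\to0$ gives $H(x,d\tau(x))\le1$.

On the level sets $\{\tau=0\}$ and $\{\tau=T\}$, we have $d\tau=0$ almost everywhere. Together with (G3), this proves (3.2). ∎

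## 4. Proof of Theorem 1

Steps 1 and 2 follow the boundary control method [B, KKL]. Steps 3 and 4 are arranged so that we need no smoothness of the travel time metric.

**Step 1: controllability.** For $m\in\mathcal G$, let $\mathcal A$ be the self-adjoint operator on $L^2(\Omega,\rho\,dx)^d$ given by the form $\int C(\varepsilon(u),\varepsilon(v))$ on $H^1(\Omega)^d$. By Korn's inequality, it has an orthonormal eigenbasis $\phi_l$, with eigenvalues $\omega_l^2$. Its kernel consists of the rigid motions $a+Jx$, with $J$ antisymmetric.

The Cauchy–Schwarz inequality gives
$$2|\sigma(u)\xi\cdot\partial_tu|\le H(x,\xi)\big(\rho|\partial_tu|^2+C(\varepsilon(u),\varepsilon(u))\big).$$
The usual weighted energy estimate therefore gives propagation with speed at most one for $\operatorname{dist}_m$.

Let $O$ be as in Theorem 2, and put $\Omega(O,s)=\{\operatorname{dist}_m(\cdot,O)<s\}$. Apply finite propagation speed and Theorem 2 to time mollifications of $\cos(t\sqrt{\mathcal A})w$. For $w\in L^2$, we obtain
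$$\cos(t\sqrt{\mathcal A})w=0\ \text{ on }(-s,s)\times O\quad\Longleftrightarrow\quad w=0\ \text{ on }\Omega(O,s).\tag{4.1}$$
Boundary traces are understood as distributions in $t$.

For $f\in C_0^\infty(-T,T)\otimes C_0^\infty(\Sigma)^d$, define
$$\mathcal Cf=\sum_l\phi_l\int\cos(\omega_lt)\,(f(t),\phi_l)_{L^2(\Sigma)}\,dt.$$
Taking orthogonal complements in (4.1) gives two statements.

- If $O\subset\Sigma$ and $s\le T$, the vectors $\mathcal Cf$ with $\operatorname{supp}f\subset(-s,s)\times O$ form a dense subspace of $L^2(\Omega(O,s))$.
- If $O\subset\Omega$, the vectors $\cos(t\sqrt{\mathcal A})w$ with $|t|<s$ and $w\in L^2(O)$ have closed span $L^2(\Omega(O,s))$.

**Step 2: a unitary equivalence.** For $f,g\in C_0^\infty(\Sigma)^d$, set
$$c_{fg}(t)=\sum_l\frac{1-\cos\omega_lt}{\omega_l^2}\,(f,\phi_l)_{L^2(\Sigma)}\,(g,\phi_l)_{L^2(\Sigma)},\tag{4.2}$$
where the quotient is $t^2/2$ if $\omega_l=0$. By the trace theorem, this is a continuous even function, bounded by a constant times $(1+t^2)\|f\|_{L^2}\|g\|_{L^2}$.

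The response to the traction $\chi(t)f$, paired with $g$, equals $\chi'*(1_{t>0}\,c_{fg})$. So $\mathcal R^{2T}_m$ determines $c_{fg}$, and hence $c_{fg}''$, on $(-2T,2T)$. The identity
$$2\cos\omega t\cos\omega s=\cos\omega(t+s)+\cos\omega(t-s)$$
shows that it determines all inner products of the vectors $\mathcal Cf$.

Now let $m_1,m_2$ be as in Theorem 1. By the assumption on $T$, the vectors $\mathcal C_if$ are dense in $L^2(\Omega,\rho_i)$. This remains true if the time supports are restricted to $(-T+\delta,T-\delta)$, for small $\delta>0$. Hence
$$W\mathcal C_1f=\mathcal C_2f$$
defines a unitary operator $W:L^2(\Omega,\rho_1)^d\to L^2(\Omega,\rho_2)^d$. It has three properties.

*(i) $W\mathcal A_1=\mathcal A_2W$.* For $f$ with the restricted support and $|s|<\delta$,
$$2\cos(s\sqrt{\mathcal A_i})\,\mathcal C_if=\mathcal C_i\big(f(\cdot+s)+f(\cdot-s)\big).$$
So $W$ intertwines the two cosine families for small $s$, and therefore their generators.

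*(ii) $W$ fixes every rigid motion $w$.* By (i), $Ww$ is a rigid motion. The identity $(\mathcal C_2f,Ww)=(\mathcal C_1f,w)$ shows that $Ww=w$ on $\Sigma$. A nonzero rigid motion cannot vanish on a piece of a hypersurface.

*(iii) $W$ intertwines distance functions.* Let $V\subset\Omega$ be the largest open set such that $W$ is the identity on $L^2(V)$. We do not yet know that $V$ is nonempty. For $z\in\Sigma\cup\overline V$, we claim that
$$W\,\min(\operatorname{dist}_{m_1}(\cdot,z),T)=\min(\operatorname{dist}_{m_2}(\cdot,z),T)\,W,\tag{4.3}$$
where the functions act by multiplication.

Indeed, let $O$ be open in $\Sigma$ or in $V$. By Step 1 and (i), $W$ maps $L^2(\Omega_1(O,s))$ onto $L^2(\Omega_2(O,s))$ for $s\le T$. So it intertwines the spectral projections of the truncated distances to $O$. Shrink $O$ to a point, and use continuity in $z$.

**Step 3: distances separate points.** Consider either of two situations:

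- $Z$ is a compact neighbourhood in $\Sigma$ of a point $x_0\in\Sigma$;
- $Z\subset\Omega$ is a closed ball and $x_0\in\partial Z$.

Define continuous maps $r_i:\overline\Omega\to C(Z)$ by $r_i(x)=\min(\operatorname{dist}_{m_i}(x,\cdot),T)$. We claim that $x_0$ has a compact neighbourhood $\mathcal K$ in $\overline\Omega$ such that
$$x\in\mathcal K,\quad \tilde x\in\overline\Omega,\quad r_1(x)=r_1(\tilde x)\quad\Longrightarrow\quad x=\tilde x.\tag{4.4}$$

Write $\operatorname{dist}=\operatorname{dist}_{m_1}$. Suppose that $x\ne\tilde x$ have the same image and that $x$ is close to $x_0$. Then $\tilde x$ is also close to $x_0$, and neither point lies in $Z$.

Use smooth local coordinates in which $\Omega\setminus Z$ is $\{x_d>0\}$. Near $x_0$, the distance is comparable with the coordinate distance. By symmetry, assume that $\tilde x_d\le x_d$. Comparing the distances to $(x_1,\dots,x_{d-1},0)$ shows that
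$$\ell:=|x-\tilde x|\le c_1x_d.$$

Fix a small $\vartheta\in(0,\frac12)$ with $\vartheta c_1\le1$. Let $x^\sharp$ be obtained from $\tilde x$ by replacing its last coordinate with $\min(\tilde x_d,x_d-\vartheta\ell)$, which is nonnegative. Then $|x^\sharp-\tilde x|\le\vartheta\ell$.

The ray from $x$ through $x^\sharp$ meets $\{x_d=0\}$ at a point $z$ with $|z-x|\le2x_d/\vartheta$. Thus $z\in Z$ if $\mathcal K$ is small, and
$$x^\sharp=z+(1-s)(x-z)\quad\text{for some }s\in(0,1].$$

Take a nearly minimizing path from $z$ to $x$, and contract it towards $z$ by the factor $1-s$. The new path stays in $\overline\Omega$ and ends at $x^\sharp$. The metric is Lipschitz in the base point, so the length is multiplied by at most
$$(1-s)(1+c_2s|x-z|)\le1-s/2$$
if $\mathcal K$ is small. Since $s|x-z|=|x-x^\sharp|\ge\ell/2$, we get
$$\operatorname{dist}(\tilde x,z)\le\operatorname{dist}(x,z)-c_3\ell+c_4\vartheta\ell.$$
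The positive constants $c_3,c_4$ do not depend on $\vartheta$. Choosing $\vartheta<c_3/c_4$ gives a contradiction, which proves (4.4).

**Step 4: $W$ is the identity.** Suppose that (4.3) holds for all $z\in Z$. By the Stone–Weierstrass and monotone class theorems,
$$W\,(g\circ r_1)=(g\circ r_2)\,W$$
for every bounded Borel function $g$ on the compact set $r_1(\overline\Omega)\cup r_2(\overline\Omega)$.

Put $\mathcal K'=r_2^{-1}(r_1(\mathcal K))$ and $\Phi=(r_1|_{\mathcal K})^{-1}\circ r_2:\mathcal K'\to\mathcal K$. By (4.4) and (ii),
$$W(aw)=1_{\mathcal K'}\,(a\circ\Phi)\,w\tag{4.5}$$
for every rigid motion $w$ and every bounded Borel function $a$ vanishing outside $\mathcal K$.

Taking $w$ constant gives $Wu=1_{\mathcal K'}\,u\circ\Phi$ for all bounded Borel vector fields $u$ vanishing outside $\mathcal K$. Apply this formula and (4.5) to $u=1_{\mathcal K}Jx$. We find that $J\Phi(x)=Jx$ almost everywhere on $\mathcal K'$, for every antisymmetric $J$. Hence $\Phi(x)=x$ almost everywhere.

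Therefore $Wu=1_{\mathcal K'}u$ on $L^2(\mathcal K)$. Since $W$ is injective, it is the identity on $L^2(\mathcal K)$.

Applying this with $Z\subset\Sigma$ shows that $V\ne\emptyset$. Suppose that $V\ne\Omega$. Since $\Omega$ is connected, there is a closed ball $Z\subset\Omega$ whose interior lies in $V$ and whose boundary contains a point $x_0\notin V$. The argument above gives $x_0\in V$, a contradiction.

So $W$ is the identity. Unitarity gives $\rho_1=\rho_2$, and (i) shows that the two elastic energy forms coincide. Testing them on rapidly oscillating functions gives $\Gamma_1=\Gamma_2$, and hence $C_1=C_2$. ∎

## 5. Proof of Theorem 3

Let $d=3$. Fix a constant medium and an inward unit normal $n$. In this section, $\eta$ denotes a real tangential vector, and $A_0,A_1,A_2$ are given by (2.1) with $\zeta'=\eta$.

We use the following facts from [H, Proposition A.1 and Section 4], with $-c^2$ there replaced by $\lambda^2$. For $\lambda\ge0$ and $(\eta,\lambda)\ne0$, there is a unique factorization
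$$\Gamma(\eta+sn)+\lambda^2\rho=(s-Q^*)A_0(s-Q)$$
with the spectrum of $Q$ in the open upper half-plane. The surface impedance tensor $Z(\eta,\lambda)=-i(A_0Q+A_1)$ is Hermitian, continuous, and positively homogeneous of degree one. The energy identity shows that it is positive definite. It satisfies the Riccati equation (see also [MF])
$$(Z-iA_1^T)A_0^{-1}(Z+iA_1)-A_2-\lambda^2\rho=0.\tag{5.1}$$
For $\eta\ne0$, the contour integral formula for $Q$ shows that $Z$ is analytic in $\lambda^2$, including the subsonic range of negative $\lambda^2$. So it is equivalent to know $Z$ for subsonic speeds or for $\lambda\ge0$.

### The impedance tensor determines the medium

Introduce the parameters
$$G=A_0^{-1},\qquad S=A_0^{-1}A_1,\qquad E=A_2-A_1^TA_0^{-1}A_1.$$
They determine $A_0,A_1,A_2$, and hence $C$, by smooth formulas. Thus $m\mapsto(G,S,E,\rho)$ is an injective immersion. Equation (5.1) is linear in these parameters:
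$$ZGZ+i(ZS-S^TZ)-E-\lambda^2\rho=0.\tag{5.2}$$
The symmetries of $C$ give $A_1n=A_0\eta$ and $A_2n=A_1^T\eta$. Therefore, for every medium,
$$Sn=\eta,\qquad En=0.\tag{5.3}$$

**Lemma 8.** Let $G'$, $S'(\eta)$, $E'(\eta)$ be real matrices, with $S'$ linear and $E'$ quadratic in $\eta$, and let $\rho'\in\mathbb R$. Suppose that $S'n=E'n=0$ and that
$$ZG'Z+i(ZS'-S'^TZ)-E'-\lambda^2\rho'=0\tag{5.4}$$
for all $(\eta,\lambda)$. Then $G',S',E',\rho'$ all vanish.

**Proof.** At $\eta=0$ we have $Z=\lambda Z_0$, where $Z_0=(\rho A_0)^{1/2}$. Comparing (5.2) and (5.4) there gives $G'=(\rho'/\rho)G$.

For $\eta\ne0$, put $z=Z(\eta,0)n$, which is nonzero. The $(n,n)$ entry of (5.4) at $\lambda=0$ is $(\rho'/\rho)\,\overline z\cdot Gz=0$. Hence $\rho'=0$ and $G'=0$.

By (5.3), the same entry of (5.2) gives
$$2\,\eta\cdot\operatorname{Im}z=-\overline z\cdot Gz<0.\tag{5.5}$$
Also $n\cdot z>0$. So $\operatorname{Im}z$ is nonzero and tangential, and $\operatorname{Re}z$ is independent of it.

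Divide (5.4) by $\lambda$ and let $\lambda\to\infty$. This gives $Z_0S'=S'^TZ_0$, so the matrix $P(\eta)=Z_0^{-1}S'(\eta)^T$ is real and symmetric. Applying (5.4) to $n$ gives $P(\eta)z=0$. Hence $P(\eta)$ has rank at most one.

A linear family of symmetric matrices of rank at most one has the form $P(\eta)=\ell(\eta)\,v\otimes v$, with $\ell$ linear and $v\ne0$ fixed. Suppose that $\ell\ne0$. Then $v\cdot z=0$ for every $\eta\ne0$, by continuity. If $v\parallel n$, this contradicts $n\cdot z>0$. Otherwise, taking $\eta$ to be the tangential part of $v$ contradicts (5.5).

So $S'=0$, and then $E'=0$. ∎

If two media have the same $Z$, subtract their equations (5.2). By (5.3), Lemma 8 applies to the difference. This proves part (a).

Lemma 8 also has an infinitesimal consequence. Let $(B,\beta)$ be a variation of $(C,\rho)$, and let $\dot A_i$ be the matrices (2.1) for $B$. The derivative of the left side of (5.1), with $Z$ held fixed, is $-\Psi$, where
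$$\Psi=Q^*\dot A_0Q+Q^*\dot A_1+\dot A_1^TQ+\dot A_2+\lambda^2\beta.$$
In the parameters of (5.2), this derivative has the form (5.4). Therefore
$$\Psi\equiv0\quad\Longrightarrow\quad(B,\beta)=0.\tag{5.6}$$

### The boundary Taylor series

For large $\lambda>0$, let $u_i$ solve $\lambda^2\rho_iu_i=\operatorname{div}\sigma_i(u_i)$ with a real traction $f\in C_0^\infty(\Sigma)^3$. The eigenfunction expansion gives
$$(u_i,f)_{L^2(\Sigma)}=\lambda\int_0^\infty e^{-\lambda t}c_{ff}(t)\,dt,$$
where $c_{ff}$ is the function (4.2) for $m_i$. These two functions agree on $[0,T)$. Using the weak formulations, we get
$$\begin{aligned}(u_2-u_1,f)_{L^2(\Sigma)}&=\int_\Omega(C_1-C_2)(\varepsilon(u_1),\varepsilon(u_2))+\lambda^2(\rho_1-\rho_2)\,u_1\cdot u_2\\&=O\big(e^{-\lambda T/2}\|f\|_{L^2}^2\big).\end{aligned}\tag{5.7}$$

Place the origin at a point of $\Sigma$, with inward normal $n$ and coordinates $(x',y)$. Take $f=\lambda f_0(\lambda x')$ near this point, where $f_0\in C_0^\infty(\mathbb R^2)^3$. Put $U_i^\lambda(x)=u_i(x/\lambda)$.

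Korn's inequality holds on $\lambda\Omega$ with a constant independent of $\lambda\ge1$. Testing the equation with $e^{2a|x|}U_i^\lambda$, for a small fixed $a>0$, therefore gives
$$\|e^{a|x|}U_i^\lambda\|_{H^1(\lambda\Omega)}=O(1).\tag{5.8}$$
After flattening the boundary, elliptic regularity also gives uniform local $H^2$ bounds. So $U_i^\lambda$ converges locally in $H^1$, up to the boundary, to the unique $H^1$ solution $U_i$ of the half-space problem with medium $m_i(0)$, parameter $\lambda=1$, and traction $f_0$. Its tangential Fourier transform is
$$\hat U_i(\eta,y)=e^{iyQ_i(\eta,1)}Z_i(\eta,1)^{-1}\hat f_0(\eta).$$

Multiply the left side of (5.7) by $\lambda$ and pass to the limit. This gives
$$\int\hat f_0^{\,*}\,(Z_2^{-1}-Z_1^{-1})\,\hat f_0\,d\eta=0$$
for every $f_0$. By polarization and homogeneity, $Z_1=Z_2$. Part (a) gives $m_1=m_2$ on $\Sigma$. We may now drop the index from $U$, $Q$ and $Z$.

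Suppose inductively that all derivatives of $m_1-m_2$ of order less than $k$ vanish on $\Sigma$, where $k\ge1$. At the chosen point,
$$m_1-m_2=y^k(B,\beta)+O(|x|^{k+1}).$$
Multiply (5.7) by $\lambda^{k+1}$ and pass to the limit, using (5.8) to control the tails. We get
$$\int_{y>0}y^k\big(B(\varepsilon(U),\varepsilon(U))+\beta|U|^2\big)\,dx=0.$$
Since $f_0$ is arbitrary, polarization and Plancherel's theorem give
$$\int_0^\infty y^k\,e^{-iyQ^*}\,\Psi\,e^{iyQ}\,dy=0$$
for every $\eta$, at $\lambda=1$.

The operator $\mathcal L\Psi=i(Q^*\Psi-\Psi Q)$ has its spectrum in the open right half-plane, and the last integral equals $k!\,\mathcal L^{-k-1}\Psi$. Hence $\Psi=0$ at $\lambda=1$, and for all $(\eta,\lambda)$ by homogeneity and continuity. By (5.6), $(B,\beta)=0$.

The point of $\Sigma$ was arbitrary, so the induction is complete. The assertion for analytic media follows because $\Omega$ is connected. ∎
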